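\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{Ex}[theorem]{Example}
\newcommand{\pl}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\Lie}{\mathcal{L}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\title{The optimal form of Brendle's inequality on static manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We find the best horizon term in Brendle's inequality on every static or substatic manifold. It is given by the torsional rigidity of the stability operator, and it requires no assumption on the curvature of the horizon. Equality characterizes a family of generalized C-metrics, which need not be warped products. We deduce a stronger reverse Penrose inequality. We also extend the comparison method of Chru\'sciel and Simon to all surface gravities, and prove the uniqueness of hyperbolic Kottler black holes of any mass in dimensions three and four and of toroidal ones in all dimensions.
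\end{abstract}
\maketitle

\section{Introduction}
Let $(M^n,g)$, $n\ge3$, be a connected Riemannian manifold whose boundary is compact and minimal. Let $f$ be a smooth function, positive in the interior, with $f=0$ and $df\ne0$ on $\pl M$. We call $(M,g,f)$ {\it substatic} if
\[ Q:=f\Ric-D^2f+\Delta f\,g\ge0, \]
and {\it static} if $Q=0$ and $\Delta f=-\epsilon nf$ with $\epsilon\in\{1,0,-1\}$. For the spacetime $-f^2dt^2+g$ these are the null energy condition and the vacuum Einstein equations. The components $N_j$ of $\pl M$ are the {\it horizons}. On each of them $|Df|$ is a constant $\kappa_j$, the {\it surface gravity}.

By a {\it region} we mean a compact connected smooth domain $\Omega\subset M$ with $\pl\Omega=\Sigma\sqcup N$, where $\Sigma$ lies in the interior of $M$ and $N=N_1\cup\dots\cup N_l$ is a union of horizons. The mean curvature $H$ of $\Sigma$ refers to the outward normal.

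Brendle \cite{B} proved an inequality of Heintze--Karcher type on substatic warped products and used it to classify their constant mean curvature hypersurfaces. X.~Wang and Y.-K.~Wang removed the warped product structure in the static case.

\begin{theorem}\cite[Theorem 1.2]{WW}\label{old}
Let $\Omega$ be a region in a static manifold with $\Sigma\neq\emptyset$ and $H>0$. If $N$ is connected and its scalar curvature satisfies $R^N>\epsilon n(n-1)$, then
\[ (n-1)\int_\Sigma\frac fH\,d\mu\ge n\int_\Omega f\,dvol+\frac{(n-1)\kappa\,|N|}{\max_N\frac12\left(R^N-\epsilon n(n-1)\right)}. \]
\end{theorem}

Later work is best described through the stability operator of the horizon,
\[ L=-\Delta_N+q,\qquad q=-|A|^2-\Ric(\nu,\nu). \]
On a static manifold $q=\frac12(R^N-\epsilon n(n-1))$. Using a Reilly formula, Li and Xia \cite{LX} independently obtained Theorem \ref{old} for substatic manifolds with several horizons, assuming that $q>0$ and that $D^2f/f$ is continuous up to $N$. Fogagnolo and Pinamonti \cite{FP} kept the second assumption, showed that $\int_{N_j}q\,d\mu>0$ is automatic, and raised the horizon term to
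\begin{equation}\label{FPterm}
(n-1)\sum_j\kappa_j\frac{|N_j|^2}{\int_{N_j}q\,d\mu}.
\end{equation}
To our knowledge this is the best bound in the literature. Borghini, Fogagnolo and Pinamonti \cite{BFP} proved that it is attained only by warped products.

We determine the best possible term. If $N_j$ is strictly stable, that is, $L>0$, its {\it torsional rigidity} is
\begin{equation}\label{torsion}
T(N_j)=\int_{N_j}L^{-1}(1)\,d\mu=\max_{\psi\not\equiv0}\frac{\big(\int_{N_j}\psi\,d\mu\big)^2}{\int_{N_j}\psi L\psi\,d\mu}.
\end{equation}
The second equality is the Cauchy--Schwarz inequality for the quadratic form of $L$, and the maximizers are the multiples of $L^{-1}(1)$.

\begin{theorem}\label{main}
Let $\Omega$ be a region in a substatic manifold with $\Sigma\ne\emptyset$ and $H>0$.
\begin{enumerate}
\item[(a)] $\Sigma$ is connected, every $N_j$ is strictly stable, and
\begin{equation}\label{HK}
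(n-1)\int_\Sigma\frac fH\,d\mu-n\int_\Omega f\,dvol\ge(n-1)\sum_{j=1}^l\kappa_j\,T(N_j).
\end{equation}
\item[(b)] If $N\neq\emptyset$, the right side of \eqref{HK} is the infimum of the left side over all hypersurfaces with $H>0$, connected or not, that bound a compact domain together with $N$.
\item[(c)] If $N\ne\emptyset$, equality holds in \eqref{HK} if and only if $\Omega\setminus N$ can be identified with $[y_1,y_2)\times\Sigma$ so that
\begin{equation}\label{Cmetric}
g=\frac1{(y+\beta)^2}\left(\frac{dy^2}{F(y)}+\gamma\right),\qquad f=\frac{\sqrt{F(y)}}{y+\beta},
\end{equation}
where $F>0$, $\gamma$ is a metric on $\Sigma$, and $\beta>-y_1$ is a function on $\Sigma$. If $M$ is static, then $\beta$ is constant.
\end{enumerate}
\end{theorem}

Taking $\psi=1$ in \eqref{torsion} gives \eqref{FPterm}. Hence \eqref{HK} is strictly stronger unless $q$ is constant on each horizon, and by (b) its horizon term cannot be increased on any manifold. No condition on $D^2f/f$ is needed. The metrics \eqref{Cmetric} have the form of the C-metric of an accelerated black hole \cite{KW}. Example \ref{example} shows that every closed connected manifold with an operator $L>0$ is the horizon of an equality case, and that our term can exceed \eqref{FPterm} by an arbitrarily large factor.

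The function $(n-1)\kappa L^{-1}(1)$ already occurs in \cite{WW}, where only its minimum is used. We take it as Neumann data in the formula of Li and Xia, on a level set of $f$ near the horizon. The papers \cite{LX,FP} prescribe constant Dirichlet data on the horizon itself.

Next let $M$ be static and asymptotically locally hyperbolic, with mass $m$ and conformal infinity $(\pl_\infty M,g_0)$ of volume $\omega$, where $\Ric(g_0)=(n-2)kg_0$. The definitions are in Section 4. Theorem \ref{main} improves the reverse Penrose inequality \cite[Corollary 1.3]{WW}.

\begin{cor}\label{revPenrose}
All horizons of an asymptotically locally hyperbolic static manifold are strictly stable, and
\[ (n-2)\,\omega\,m\le\sum_j\kappa_j\big(|N_j|-(n-1)T(N_j)\big). \]
\end{cor}

The interest in such bounds comes from the program of Chru\'sciel and Simon \cite{CS} for proving that the Kottler black holes are unique. For $n=3$ and $k=-1$ it was carried out by Lee and Neves \cite{LN}, and later by Borghini \cite{Bo}, when all surface gravities are at most $1$. This is the range of nonpositive mass. Harvie and Wang \cite{HW} used \eqref{FPterm} to reduce the case of positive mass to a conjectured Penrose inequality, and to settle the case $n=3$, $k=0$ without spherical horizons. See also the recent work \cite{G}. By a separate comparison argument we remove the restriction on the surface gravity and reach higher dimensions.

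\begin{theorem}\label{unique}
Let $(M^n,g,f)$ be an asymptotically locally hyperbolic static manifold with $\pl M\ne\emptyset$, and let $N_1$ be a horizon with the largest surface gravity. Then $(M,g,f)$ is a Kottler space in each of the following cases:
\begin{enumerate}
\item[(a)] $k=-1$, $n=3$, and $\chi(N_1)\le\chi(\pl_\infty M)$;
\item[(b)] $k=-1$, $n=4$, and $N_1$ is diffeomorphic to $\pl_\infty M$;
\item[(c)] $k=0$, $n\ge3$, and $N_1$ carries no metric of positive scalar curvature, as when $N_1$ is a torus.
\end{enumerate}
\end{theorem}

For $k=1$ we do not prove uniqueness. We do obtain the sharp bound $\max_j\kappa_j\ge\sqrt{n(n-2)}$, which is proved in \cite{HW} for $n=3$ under a topological assumption.

Finally, we consider compact manifolds, which arise for positive cosmological constant. The next result extends the inequality between two horizons in \cite[Corollary 1.5]{WW}.

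\begin{cor}\label{compact}
The boundary of a compact substatic manifold has Morse index at most one. If a horizon $N_0$ is unstable, then the other horizons $N_1,\dots,N_l$ are strictly stable, and every $\psi\in C^\infty(N_0)$ with $\int_{N_0}\psi L\psi\,d\mu<0$ satisfies
\begin{equation}\label{two}
(n-1)\kappa_0\frac{\big(\int_{N_0}\psi\,d\mu\big)^2}{-\int_{N_0}\psi L\psi\,d\mu}\ge n\int_Mf\,dvol+(n-1)\sum_{j=1}^l\kappa_jT(N_j).
\end{equation}
\end{cor}

In dimension three, the number and the index of unstable static horizons were studied with minimal surface methods in \cite{A,CLS}.

Section 2 contains the facts we need about the horizon, and Section 3 the proof of Theorem \ref{main}. Corollary \ref{revPenrose} and Theorem \ref{unique} are proved in Section 4, and Corollary \ref{compact} in Section 5.

\section{The stability operator of the horizon}
Let $\Omega$ be a region in a substatic manifold. We write $D$ for the connection of $g$ and $\na$ for that of a hypersurface, and we set $A=D\nu$ and $H=\tr A$. From now on we omit the measures from integrals.

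For small $\delta>0$, let $S_\delta$ be the part of $\{f=\delta\}$ near $N$, with normal $\nu=Df/|Df|$. We identify $S_\delta$ with $N$ by the flow of $Df/|Df|^2$. Removing the collar between $N$ and $S_\delta$ from $\Omega$ leaves a compact connected domain $\Omega_\delta$. Note that $\nu$ points into $\Omega_\delta$ along $S_\delta$.

\begin{lem}\label{level}
The function $\kappa=|Df|$ is locally constant on $N$. On $S_\delta$ we have $H/f=q/\kappa+O(\delta)$.
\end{lem}
\begin{proof}
On $N$ we have $Q(\nu,\nu)=\Delta_Nf+H\pl_\nu f=0$. Since $Q\ge0$, it follows that $0=Q(\nu,e)=-e(|Df|)$ for every tangent vector $e$. The family $S_\delta$ leaves the minimal hypersurface $N$ with normal speed $1/\kappa$. Thus $H=\delta L(1/\kappa)+O(\delta^2)=\delta q/\kappa+O(\delta^2)$.
\end{proof}

For small $\delta$ the tensor $G=|Df|\,g-fA$ on $S_\delta$ is positive definite. For $a\in C^\infty(N)$, Lemma \ref{level} gives
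\begin{equation}\label{I}
I_\delta(a):=\int_{S_\delta}\Big(G^{-1}(da,da)+\frac Hfa^2\Big)\longrightarrow I(a):=\sum_j\frac1{\kappa_j}\int_{N_j}aLa
\end{equation}
as $\delta\to0$.

If $N$ is strictly stable, we let $a_0$ be the solution of
\[ La_0=(n-1)\kappa\quad\text{on }N. \]
It is positive by the maximum principle, and
\begin{equation}\label{a0}
\int_Na_0=(n-1)\sum_j\kappa_jT(N_j),\qquad I(a_0)=(n-1)\int_Na_0.
\end{equation}
The next lemma gives its geometric meaning; compare the approximate conformal Killing field in \cite[Section 2]{WW}.

\begin{lem}\label{CK}
A vector field $X$ on $\Omega\setminus N$ with $\Lie_Xg=2fg$ extends smoothly to $N$, and $L\langle X,\nu\rangle=(n-1)\kappa$ there.
\end{lem}
\begin{proof}
Differentiating the equation and permuting indices gives
\[ D_iD_jX_k=(\mathrm{Rm}*X)_{ijk}+f_ig_{jk}+f_jg_{ik}-f_kg_{ij}. \]
Along the geodesics normal to $N$, this is a linear system of ordinary differential equations for $(X,DX)$ with coefficients smooth up to $N$. Hence $X$ extends smoothly.

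The flow of $X$ is conformal, so it changes the mean curvature of $S_\delta$ at the rate $(n-1)\pl_\nu f-fH$. The general formula for this rate is
\[ -\Delta_{S_\delta}\langle X,\nu\rangle-\big(|A|^2+\Ric(\nu,\nu)\big)\langle X,\nu\rangle+\langle X,\na H\rangle. \]
Equate the two and let $\delta\to0$.
\end{proof}

\section{The optimal inequality on substatic manifolds}
The key estimate is the following lemma, in which $\Sigma$ may be empty. Identity \eqref{Reilly} in its proof is the pointwise form of the formula of Li and Xia \cite{LX}; see also \cite{FP}.

\begin{lem}\label{key}
Let $c\in\mathbb R$ and $a\in C^\infty(N)$. Suppose that $w\in C^\infty(\Omega_\delta)$ is locally constant on $\Sigma$ and that $X=f^2Dw$ satisfies
\begin{equation}\label{BVP}
\dv X=ncf\ \text{ in }\Omega_\delta,\qquad\langle X,\nu\rangle=a\ \text{ on }S_\delta.
\end{equation}
Then $B=\frac1{2f}\Lie_Xg$ satisfies
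\[ \int_{\Omega_\delta}f|B-cg|^2+\int_\Sigma\frac Hf\langle X,\nu\rangle^2\le n(n-1)c^2\int_{\Omega_\delta}f+I_\delta(a). \]
\end{lem}
\begin{proof}
We have
\[ B=fD^2w+df\otimes dw+dw\otimes df,\qquad\tr B=f\Delta w+2\langle Df,Dw\rangle=nc. \]
By the Ricci identity,
\begin{align*}
\dv B&=f\,d\Delta w+\Delta w\,df+2D^2w(Df,\cdot)+(f\Ric+D^2f+\Delta f\,g)(Dw,\cdot),\\
d\tr B&=f\,d\Delta w+\Delta w\,df+2D^2w(Df,\cdot)+2D^2f(Dw,\cdot).
\end{align*}
The difference is $Q(Dw,\cdot)$. Therefore $Z=B(X)-(\tr B)X$ satisfies
\begin{equation}\label{Reilly}
\begin{split}
\dv Z&=f\big(|B|^2-(\tr B)^2\big)+f^2Q(Dw,Dw)\\
&\ge f|B-cg|^2-n(n-1)c^2f.
\end{split}
\end{equation}

On any hypersurface $S$,
\[ \langle Z,\nu\rangle=f^2B(\na w,\nu)-\langle X,\nu\rangle\tr_SB. \]
On $\Sigma$ we have $\na w=0$ and $\tr_\Sigma B=fH\pl_\nu w$, so $\langle Z,\nu\rangle=-\frac Hf\langle X,\nu\rangle^2$. On $S_\delta$ the function $f$ is constant and $\pl_\nu w=a/f^2$. With $Y=f\na w$ we get
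\[ f^2B(\na w,\nu)=\langle Y,\na a\rangle+G(Y,Y),\qquad\tr_{S_\delta}B=\dv_{S_\delta}Y+\frac Hfa. \]
Integrating by parts and completing the square,
\[ \int_{S_\delta}\langle Z,\nu\rangle=\int_{S_\delta}\Big(G(Y,Y)+2\langle Y,\na a\rangle-\frac Hfa^2\Big)\ge-I_\delta(a). \]
The lemma now follows from $\int_{\Omega_\delta}\dv Z=\int_\Sigma\langle Z,\nu\rangle-\int_{S_\delta}\langle Z,\nu\rangle$.
\end{proof}

The operator $\dv(f^2D\,\cdot\,)$ is uniformly elliptic on $\Omega_\delta$, and $\Sigma$ is disjoint from $S_\delta$. Thus, when $\Sigma\neq\emptyset$, problem \eqref{BVP} has a unique smooth solution with any given smooth values on $\Sigma$.

\begin{proof}[Proof of Theorem \ref{main}(a)]
Suppose that $\Sigma$ is disconnected. Solve \eqref{BVP} with $c=0$ and $a=0$, taking $w=1$ on one component of $\Sigma$ and $w=0$ on the others. Lemma \ref{key} gives $\langle X,\nu\rangle=0$ on $\Sigma$. Then $\int_{\Omega_\delta}f^2|Dw|^2=\int_\Sigma w\langle X,\nu\rangle=0$, a contradiction.

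From now on we take $w=0$ on $\Sigma$. The divergence theorem gives
\begin{equation}\label{flux}
\int_\Sigma\langle X,\nu\rangle=nc\int_{\Omega_\delta}f+\int_{S_\delta}a.
\end{equation}
Let $c=0$. By \eqref{flux}, the Cauchy--Schwarz inequality, Lemma \ref{key} and \eqref{I},
\[ \Big(\int_Na\Big)^2\le I(a)\int_\Sigma\frac fH\qquad\text{for all }a\in C^\infty(N). \]
Choose $a$ to be a positive first eigenfunction of $L$ on $N_j$, and zero on the other horizons. Then $I(a)>0$, so $N_j$ is strictly stable.

Now let $w_\delta$ be the solution with $c=1$ and $a=a_0$, and let $X_\delta$ and $B_\delta$ be the associated fields. Expanding the second square below and using Lemma \ref{key}, \eqref{flux}, \eqref{I} and \eqref{a0}, we find
\begin{equation}\label{deficit}
\begin{split}
&\int_{\Omega_\delta}f|B_\delta-g|^2+\int_\Sigma\frac Hf\Big(\langle X_\delta,\nu\rangle-(n-1)\frac fH\Big)^2\\
&\quad\le n(n-1)\int_{\Omega_\delta}f+I_\delta(a_0)-2(n-1)\Big(n\int_{\Omega_\delta}f+\int_{S_\delta}a_0\Big)\\
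&\qquad+(n-1)^2\int_\Sigma\frac fH\\
&\quad=(n-1)\left[(n-1)\int_\Sigma\frac fH-n\int_\Omega f-\int_Na_0\right]+o(1).
\end{split}
\end{equation}
Letting $\delta\to0$ proves \eqref{HK}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(b)]
Applying (a) to each component of the enclosed domain shows that the infimum is at least $\int_Na_0$. Let $\Sigma_t$ be the normal graph of $ta_0$ over $N$. On $\Sigma_t$,
\[ H=(n-1)\kappa t+O(t^2),\qquad f=\kappa a_0t+O(t^2). \]
Thus $H>0$ for small $t>0$. As $t\to0$, we have $(n-1)\int_{\Sigma_t}f/H\to\int_Na_0$, while the enclosed volume tends to zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(c)]
{\it Step 1: \eqref{Cmetric} gives equality.} The field $X=-\sqrt F\,\pl_y$ is Killing for $dy^2/F+\gamma$, so $\Lie_Xg=2fg$. It is normal to $\Sigma$, and tracing this equation over $\Sigma$ gives $H\langle X,\nu\rangle=(n-1)f$. By Lemma \ref{CK}, $\langle X,\nu\rangle=a_0$ on $N$. Integrating $\dv X=nf$ over $\Omega$ gives equality in \eqref{HK}.

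{\it Step 2: equality gives a conformal Killing field.} If equality holds, both terms on the left of \eqref{deficit} tend to zero. On a fixed domain $K=\Omega_{\delta_0}$, every vector field $Y$ satisfies
\[ \|Y\|_{W^{1,2}(K)}\le C\big(\|\Lie_Yg\|_{L^2(K)}+\|Y\|_{L^2(\Sigma)}\big). \]
This follows from Korn's inequality by the usual compactness argument, because a Killing field that vanishes on a hypersurface is zero. Since $w_\delta=0$ on $\Sigma$, the field $X_\delta$ is normal to $\Sigma$, and so it is bounded in $L^2(\Sigma)$. Hence $w_\delta$ is bounded in $W^{2,2}(K)$. A subsequence converges weakly on every such $K$ to a function $w$, and $X=f^2Dw$ satisfies
\[ \Lie_Xg=2fg\ \text{ in }\Omega\setminus N,\qquad w=0,\quad X=(n-1)\frac fH\nu\ \text{ on }\Sigma. \]
By elliptic regularity, $w$ is smooth on $\Omega\setminus N$.

{\it Step 3: the form of the metric.} With the metric $\hat g=f^{-2}g$, the manifold $\Omega\setminus N$ is complete and noncompact, and its boundary $\Sigma$ is connected. The conformal field $X$ is the $\hat g$-gradient of $w$, so $\hat D^2w$ is a multiple of $\hat g$. As in \cite{BFP}, we use the classical splitting for such functions \cite{T}. Flow $\Sigma$ along $-X/|X|_{\hat g}$. As long as $X\ne0$, the leaves lie in distinct level sets of $w$, the flow lines are normal geodesics, and
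\[ \hat g=dt^2+\zeta(t)^2\gamma,\qquad X=-\zeta(t)\pl_t \]
for a metric $\gamma$ on $\Sigma$. If $\zeta$ tended to zero at a finite time, every normal geodesic would have a focal point at that time. Then $\Omega\setminus N$ would lie within bounded distance of $\Sigma$ and would be compact. So the flow exists for all time. It covers $\Omega\setminus N$, because every point is joined to $\Sigma$ by a minimizing geodesic.

Put $\phi=1/(f\zeta)$. Then $X$ is Killing for $\phi^2g=\zeta^{-2}dt^2+\gamma$. Together with $\Lie_Xg=2fg$ this gives $X\phi=-f\phi$, that is, $\pl_t\phi=\zeta^{-2}$. Hence $\phi=y+\beta$, where $y=\int_0^t\zeta^{-2}$ and $\beta$ is a function on $\Sigma$. Setting $F=\zeta^{-2}$ yields \eqref{Cmetric}.

{\it Step 4: the static case.} For any metric \eqref{Cmetric}, write $\phi=y+\beta$. The spacetime metric is $\bar g=\phi^{-2}(g_2+\gamma)$ with $g_2=-F\,d\tau^2+dy^2/F$. The Ricci tensor of $g_2$ is $-\frac12F''g_2$, and the $g_2$-Hessian of $y$ is $\frac12F'g_2$. Up to a multiple of $\bar g$, the Ricci tensor of $\bar g$ is therefore
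\[ -\tfrac12F''g_2+\Ric_\gamma+\tfrac{n-1}{\phi}\big(\tfrac12F'g_2+\na^2_\gamma\beta\big). \]
The tensor $\Ric_{\bar g}+\frac{\Delta f}f\bar g$ annihilates $\pl_\tau$ and restricts to $Q/f$ on $M$. Hence
\begin{equation}\label{Qformula}
\frac Qf=\Ric_\gamma+\frac{n-1}\phi\na^2_\gamma\beta+\frac12\Big(F''-\frac{(n-1)F'}\phi\Big)\gamma.
\end{equation}

Suppose that $Q=0$ and that $\beta$ is not constant. Multiplying \eqref{Qformula} by $\phi$ and differentiating in $y$ gives
\[ \Ric_\gamma=\tfrac12\big((n-2)F''-\phi F'''\big)\gamma. \]
By \eqref{Qformula}, $\na\beta$ is then a conformal Killing field of $\gamma$. The Kazdan--Warner identity $\int_\Sigma\langle\na R_\gamma,\na\beta\rangle_\gamma\,d\mu_\gamma=0$ (see \cite{BE}) gives $F'''=0$, and \eqref{Qformula} becomes
\[ \na_\gamma^2\beta=\tfrac12(F'-\phi F'')\gamma. \]
Evaluating at the extrema of $\beta$, we get $(y+\min\beta)F''\le F'\le(y+\max\beta)F''$. So $F''\ge0$ and $F'\ge0$. But $\sqrt F=f/|X|$ tends to zero at $N$, since $\langle X,\nu\rangle=a_0>0$ there. This is a contradiction.
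\end{proof}

In the static equality case we may thus take $\beta=0$ and $s=1/y$. Then \eqref{Qformula} shows that $\Ric_\gamma=(n-2)k\gamma$ for a constant $k$, and that $g=f^{-2}ds^2+s^2\gamma$ with $f^2=k-\epsilon s^2-2ms^{2-n}$. The substatic equality cases are far more numerous.

\begin{Ex}\label{example}
Let $(N,g_N)$ be any closed connected manifold, let $\kappa>0$, and let $q$ be any smooth function with $L=-\Delta_N+q>0$. Put
\[ a_0=(n-1)\kappa L^{-1}(1),\quad\beta=1/a_0,\quad\gamma=\beta^2g_N,\quad F=-2\kappa y+Cy^2, \]
for $-\frac12\min\beta\le y\le0$. Since $F'<0$, formula \eqref{Qformula} shows that \eqref{Cmetric} is substatic when $C$ is large.

Substitute $y=-\frac\kappa C(\cosh(\sqrt Cr)-1)$, so that $dy^2/F=dr^2$ and $\sqrt F=\frac\kappa{\sqrt C}\sinh(\sqrt Cr)$. We see that $\{y=0\}$ is a smooth totally geodesic horizon with metric $g_N$ and surface gravity $\kappa$. By Lemma \ref{CK} applied to $-\sqrt F\,\pl_y$, its stability operator sends $a_0$ to $(n-1)\kappa$, so this operator is $L$. Every slice with $y<0$ has $H=(n-1)\sqrt F>0$ and gives equality in \eqref{HK}.

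Now take $q=1+\lambda\eta$, where $\eta\ge0$, $\eta\not\equiv0$, and $\eta$ vanishes on an open set. As $\lambda\to\infty$, the term \eqref{FPterm} tends to zero. A test function supported in that open set shows that $T(N)$ stays bounded away from zero.
\end{Ex}

\section{Asymptotically locally hyperbolic static manifolds}
We use the expansions of \cite[Section 4]{WW} as our definition.

\begin{defn}
A static manifold with $\epsilon=-1$ is {\it asymptotically locally hyperbolic} if the complement of a compact set is $(0,\rho_0)\times\pl_\infty M$, and there $g=\rho^{-2}(d\rho^2+h_\rho)$ with $h_\rho$ and $\rho f$ smooth up to $\rho=0$ and
\begin{align*}
h_\rho&=\Big(1-\frac{k\rho^2}4\Big)^2g_0+\frac{\rho^n}n\tau+O(\rho^{n+1}),\\
\rho f&=1+\frac{k\rho^2}4-\frac{\tr_{g_0}\tau}{2n}\rho^n+O(\rho^{n+1}).
\end{align*}
Here $(\pl_\infty M,g_0)$ is closed, has volume $\omega$, and satisfies $\Ric(g_0)=(n-2)kg_0$ with $k\in\{-1,0,1\}$, and $\tau$ is a symmetric two-tensor on it. The {\it mass} $m$ is the average of $\mathfrak m=\frac{\tr_{g_0}\tau}{2(n-1)}$ over $\pl_\infty M$.
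\end{defn}

With this normalization the {\it Kottler space}
\[ g=V^{-2}ds^2+s^2g_0,\qquad f=V=\sqrt{k+s^2-2ms^{2-n}} \]
has mass $m$. If its horizon is at $s=\sigma$, its surface gravity is
\[ K(\sigma)=\frac12\Big(n\sigma+\frac{(n-2)k}\sigma\Big). \]

\begin{proof}[Proof of Corollary \ref{revPenrose}]
We follow \cite{WW}. On the level set $\Sigma_\rho$, with $\nu=-\rho\pl_\rho$,
\begin{align*}
\frac H{n-1}&=\frac{1+k\rho^2/4}{1-k\rho^2/4}-\mathfrak m\rho^n+O(\rho^{n+1}),\\
(n-1)\frac fH-\pl_\nu f&=-(n-2)\mathfrak m\rho^{n-1}+O(\rho^n).
\end{align*}
For small $\rho$, Theorem \ref{main} applies to the region $\Omega$ inside $\Sigma_\rho$. Since $\Delta f=nf$, we have $n\int_\Omega f=\int_{\Sigma_\rho}\pl_\nu f-\sum_j\kappa_j|N_j|$. Substitute this in \eqref{HK} and let $\rho\to0$.
\end{proof}

The same application of Theorem \ref{main} shows that $\pl_\infty M$ is connected. Theorem \ref{unique} will follow from the next comparison.

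\begin{prop}\label{compare}
Suppose that $\pl M\ne\emptyset$, and let $N_1$ be a horizon with the largest surface gravity $\kappa$. Then the equation $K(\sigma)=\kappa$ has a positive root. In particular, $\kappa\ge\sqrt{n(n-2)}$ if $k=1$. Let $\sigma_*$ be the largest root. Either $(M,g,f)$ is the Kottler space with horizon at $s=\sigma_*$, or
\begin{equation}\label{strict}
R^{N_1}>\frac{(n-1)(n-2)k}{\sigma_*^2}\qquad\text{and}\qquad\sum_j\kappa_j|N_j|<\kappa\,\omega\,\sigma_*^{n-1}.
\end{equation}
\end{prop}

Following Beig--Simon \cite{BS} and Chru\'sciel--Simon \cite{CS}, we compare $|Df|$ with its value in a model. The difference satisfies an elliptic inequality whose zeroth order term has the sign required by the weak maximum principle only for models of nonpositive mass. This causes the restriction in \cite{CS,LN,Bo}. We instead move through a two-parameter family of models, in the manner of Serrin's sweeping principle. Only the strong maximum principle for nonnegative functions is then needed, and it has no sign condition.

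For $\lambda,\sigma>0$, set
\[ k'=\frac{\sigma(2\lambda-n\sigma)}{n-2},\qquad m'=\frac{\sigma^{n-1}(\lambda-\sigma)}{n-2},\qquad p(s)=s+(n-2)m's^{1-n}. \]
The function $k'+s^2-2m's^{2-n}$ vanishes at $s=\sigma$ and has derivative $2p$. Moreover $p(\sigma)=\lambda$ and $s^{n-1}p$ is increasing, so $p>0$ on $[\sigma,\infty)$. Hence the equation $t^2=k'+s^2-2m's^{2-n}$ defines $s\ge\sigma$ as a smooth function of $(t^2,\lambda,\sigma)$. Let
\begin{equation}\label{P}
\begin{split}
P(t)=P_{\lambda,\sigma}(t)&=p(s)^2-t^2\\
&=-k'+2(n-1)m's^{2-n}+(n-2)^2m'^2s^{2-2n}.
\end{split}
\end{equation}
From $ds/dt=t/p$ we get $P'=-2(n-1)(n-2)m's^{-n}t$, and then
\begin{equation}\label{ODE}
\Big(P''-\frac{P'}t\Big)(P+t^2)+ntP'=\frac n{2(n-1)}P'^2.
\end{equation}
On $M$, put
\[ \Psi=|Df|^2-f^2,\qquad u=u_{\lambda,\sigma}=P(f)-\Psi,\qquad\Delta_f=\Delta-f^{-1}\langle Df,D\,\cdot\,\rangle. \]

\begin{lem}\label{SMP}
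At interior points where $Df\ne0$,
\begin{equation}\label{elliptic}
\Delta_fu-\frac n{n-1}\frac{P'(f)}{|Df|^2}\langle Df,Du\rangle+\Big(P''(f)-\frac{P'(f)}f\Big)u\le0.
\end{equation}
If $u\ge0$ on $M$, then either $u\equiv0$ or $u>0$ in the interior of $M$.
\end{lem}
\begin{proof}
The tensor $E=\Ric+(n-1)g$ is trace free and divergence free, and $D^2f=f(E+g)$. Hence $D\Psi=2fE(Df)$ and $\Delta_f\Psi=2f^2|E|^2$, as in \cite{W}. Since $|E(Df)|^2\le\frac{n-1}n|E|^2|Df|^2$,
\begin{equation}\label{Kato}
\Delta_f\Psi\ge\frac n{2(n-1)}\frac{|D\Psi|^2}{|Df|^2}.
\end{equation}
On the other hand, $|Df|^2=P(f)+f^2-u$, and \eqref{ODE} gives
\[ \Delta_fP(f)=\Big(P''-\frac{P'}f\Big)|Df|^2+nfP'=\frac n{2(n-1)}P'^2-\Big(P''-\frac{P'}f\Big)u. \]
Subtracting \eqref{Kato} and using $D\Psi=P'Df-Du$ yields \eqref{elliptic}. At a zero of $u$ we have $|Df|=p>0$. So if $u\ge0$, the strong maximum principle shows that the set of interior zeros of $u$ is open. It is also closed in the interior, which is connected.
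\end{proof}

\begin{proof}[Proof of Proposition \ref{compare}]
{\it Step 1: sweeping.} Let $\sigma_*\ge0$ be the least number such that $K>\kappa$ on $(\sigma_*,\infty)$. The set
\[ \mathcal P=\{(\lambda,\sigma):\sigma>\sigma_*,\ \kappa<\lambda<K(\sigma)\} \]
is connected. For $(\lambda,\sigma)\in\mathcal P$ we have $u=\lambda^2-\kappa_j^2>0$ on each $N_j$. The expansions give $\Psi\to-k$ at infinity, so $u\to k-k'$ by \eqref{P}, locally uniformly in $(\lambda,\sigma)$. This limit is positive, because $\lambda<K(\sigma)$ is equivalent to $k'<k$.

It follows that the set of parameters for which $u>0$ on $M$ is open in $\mathcal P$. By Lemma \ref{SMP} it is also closed in $\mathcal P$. It contains $(\sigma,\sigma)$ for large $\sigma$, since $P_{\sigma,\sigma}=\sigma^2$ and $\Psi$ is bounded. Therefore $u>0$ for all $(\lambda,\sigma)\in\mathcal P$.

Suppose that $\sigma_*=0$. Then $k=1$ and $\kappa<\min K=\sqrt{n(n-2)}$. Fix $\lambda$ between these two numbers and let $\sigma\to0$. Then $k'$ and $m'$ tend to zero through positive values, and $s^2\ge t^2-k'$. Thus $P(t)\to0$ for each $t>0$. We conclude that $|Df|\le f$, which contradicts $\kappa>0$.

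Hence $\sigma_*>0$, and it is the largest root of $K=\kappa$. The point $(\kappa,\sigma_*)$ lies in the closure of $\mathcal P$. From now on we use these parameters, for which $k'=k$ and $u\ge0$. We regard $s$ and $p$ as functions on $M$ by setting $t=f$, so that $u=p^2-|Df|^2$.

{\it Step 2: the case $u\equiv0$.} Here $|Df|=p>0$ and $|Ds|=f$, and equality holds in \eqref{Kato}. Thus $E$ is a multiple of $g$ on $Df^\perp$, and the level sets of $f$ are umbilic. Their mean curvature is
\[ \frac{\Delta f-D^2f(\nu,\nu)}{p}=\frac{(n-1)f-\frac12P'(f)}p=\frac{(n-1)f}s. \]
Since $f$ is proper, $M=[\sigma_*,\infty)\times N_1$ and $g=f^{-2}ds^2+s^2\gamma$. The metrics induced by $s^{-2}g$ on the level sets converge to $g_0$, so $\gamma$ is isometric to $g_0$. This is the Kottler space.

{\it Step 3: the case $u>0$ in the interior.} For the area bound we use Borghini's vector field \cite{Bo}. The function $\Theta=s^{n-1}p$ satisfies $D\Theta=nf\Theta p^{-2}Df$, so
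\[ \dv\frac{Df}\Theta=\frac{nfu}{\Theta p^2}>0 \]
in the interior. The flux of $Df/\Theta$ through $\Sigma_\rho$ tends to $\omega$, and $\Theta=\kappa\sigma_*^{n-1}$ on $\pl M$. This gives the second inequality in \eqref{strict}.

Near $N_1$, the identity $D|Df|^2=2f(\Ric+ng)(Df)$ gives $|Df|^2=\kappa^2+(n-q)f^2+O(f^3)$, where $q=\frac12(R^{N_1}+n(n-1))$. The same formula holds in the model. Hence
\begin{equation}\label{uexp}
u=\frac12\Big(R^{N_1}-\frac{(n-1)(n-2)k}{\sigma_*^2}\Big)f^2+O(f^3).
\end{equation}
Near $N_1$ we have $P'(f)=O(f)$, and the coefficient of $u$ in \eqref{elliptic} is bounded. For a large constant $C>0$, the operator
\[ \mathcal A=\Delta_f-\frac n{n-1}\frac{P'(f)}{|Df|^2}\langle Df,D\,\cdot\,\rangle-C \]
therefore satisfies $\mathcal Au\le0$ there. The function $v=f^2+f^3$ satisfies $\mathcal Av=3\kappa^2f+O(f^2)$, which is positive on a thin collar $\{0<f\le\delta\}$ of $N_1$. Choose $\eta>0$ with $u\ge\eta v$ on the boundary of this collar. Since $\mathcal A(u-\eta v)<0$, the function $u-\eta v$ has no negative interior minimum. Thus $u\ge\eta f^2$ in the collar, and \eqref{uexp} gives the first inequality in \eqref{strict}.
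\end{proof}

\begin{proof}[Proof of Theorem \ref{unique}]
We must exclude \eqref{strict}. In case (a), \eqref{strict} and the Gauss--Bonnet theorem would give
\[ 2\pi\chi(N_1)>-\sigma_*^{-2}|N_1|>-\omega=2\pi\chi(\pl_\infty M). \]
In case (b), $(\pl_\infty M,g_0)$ is a closed hyperbolic three-manifold. By Perelman's work \cite{P} (see \cite{AST}), every metric on it with scalar curvature at least $-6$ has volume at least $\omega$. By \eqref{strict}, the metric $\sigma_*^{-2}g|_{N_1}$ would violate this. In case (c), \eqref{strict} would give $R^{N_1}>0$.
\end{proof}

\section{Compact manifolds and positive cosmological constant}
When $M$ is compact, Lemma \ref{key} applies with $\Omega=M$ and $\Sigma=\emptyset$.

\begin{proof}[Proof of Corollary \ref{compact}]
For $a\in C^\infty(\pl M)$, the Neumann problem \eqref{BVP} is solvable when $nc\int_{\Omega_\delta}f=-\int_{S_\delta}a$. Lemma \ref{key} and \eqref{I} then give
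\begin{equation}\label{closed}
I(a)+\frac{n-1}{n\int_Mf}\Big(\int_{\pl M}a\Big)^2\ge0.
\end{equation}
So $I$ is nonnegative on the hyperplane $\{\int_{\pl M}a=0\}$. The index of $I$ is the Morse index of $\pl M$, which is therefore at most one.

Let $\psi$ be as in the statement. By \eqref{closed}, $\int_{N_0}\psi\ne0$. Write the left side of \eqref{two} as $(n-1)\theta$, so that $\theta>0$. The multiple of $\psi$ with integral $-x$ contributes $-x^2/\theta$ to $I$. Combine it with a first eigenfunction $\varphi$ on $N_j$ of integral $x>0$. Then \eqref{closed} gives $I(\varphi)\ge x^2/\theta>0$, so $N_j$ is strictly stable.

Finally, take $a=a_0$ on $N_1\cup\dots\cup N_l$, and on $N_0$ take the multiple of $\psi$ with integral $-x$, where $x$ is the right side of \eqref{two}. Then $\int_{\pl M}a=-n\int_Mf$. By \eqref{a0}, inequality \eqref{closed} reads $-x^2/\theta+(n-1)x\ge0$, which is \eqref{two}.
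\end{proof}

If $M$ is static with $\epsilon=1$, then $n\int_Mf=\sum_{j=0}^l\kappa_j|N_j|$. If the average of $R^{N_0}$ is less than $n(n-1)$, we may take $\psi=1$ and obtain
\[ \kappa_0|N_0|\left(\frac{2(n-1)|N_0|}{\int_{N_0}\big(n(n-1)-R^{N_0}\big)}-1\right)\ge\sum_{j=1}^l\kappa_j\big(|N_j|+(n-1)T(N_j)\big). \]
Under the pointwise curvature assumptions of \cite[Corollary 1.5]{WW}, that result follows from the case $l=1$ by the Cauchy--Schwarz inequality.

\end{document}
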